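\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\step}[1]{\medskip\textsf{#1}}

\title{Mixing times and spectral gaps of shuffle groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A perfect shuffle cuts a deck of $kn$ cards into $k$ equal piles and interleaves them in one of $k!$ orders. The groups $G_{k,kn}$ generated by these shuffles have been classified. This tells us which arrangements can be reached, but not how quickly. We prove that, outside the product and affine families, the Cayley graph of $G_{k,kn}$ with respect to the perfect shuffles has spectral gap at least $(k\log_2 kn)^{-C}$, and that random perfect shuffles mix any $r$ cards in $r(k\log_2 kn)^{C}$ steps, where $C$ is an absolute constant. For fixed $k$, both bounds are optimal up to a power of $\log n$. In particular, if $n$ is not a power of $2$, then choosing between the in-shuffle and the out-shuffle by coin tosses mixes the shuffle group on $2n$ cards in $n(\log n)^{O(1)}$ steps.
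\end{abstract}

\section{Introduction}

Cut a deck of $kn$ cards into $k$ piles of the same size, put the piles in some order, and rebuild the deck by taking one card from each pile in turn. This is a perfect shuffle. For $k=2$ there are two of them, the in-shuffle and the out-shuffle of card magic. A perfect shuffle leaves nothing to chance, but the dealer may choose the order of the piles at random each time. With two piles this costs one coin toss per shuffle. How many shuffles are then needed to randomize the deck?

\smallskip
Write $[m]=\{0,1,\ldots,m-1\}$, and number the positions by $[kn]$. The standard shuffle $\sigma$ and the pile permutations $\rho_\tau$, for $\tau\in\Sym([k])$, are given by
\[
(i+jn)^\sigma=ki+j,\qquad (i+jn)^{\rho_\tau}=i+j^\tau n\qquad(i\in[n],\ j\in[k]).
\]
The set of perfect shuffles is $S=\{\rho_\tau\sigma\mid\tau\in\Sym([k])\}$, and the shuffle group is $G_{k,kn}=\langle S\rangle$. Let $K$ be the normal closure in $G_{k,kn}$ of the elements $\rho_\tau$. Every product of $T$ perfect shuffles lies in the coset $K\sigma^T$.

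\smallskip
Diaconis, Graham and Kantor \cite{DGK} determined $G_{2,2n}$ in 1983 and raised the problem for more piles. Medvedoff and Morrison \cite{MM} found a wreath product when $n$ is a power of $k$, and Cohen, Harmse, Morrison and Wright \cite{CHMW} found an affine group when $k=4$ and $n$ is an odd power of $2$. We call $(k,n)$ \emph{generic} if $k\ge2$ and it lies in neither family; here $1$ counts as a power of $k$. After the work of Amarra, Morgan and Praeger \cite{AMP}, it was proved by Xia, Zhang, Zhang and Zhu \cite{XZZZ} that $G_{k,kn}\ge\Alt([kn])$ for all generic pairs with $k\ge3$. The last case came from the $2$-transitivity theorem of Zhang \cite{Zhang}. In 2026, Marsh \cite{Marsh} showed that the cyclic permutations of the piles already suffice.

\smallskip
These results say nothing about the number of shuffles required. The only earlier bounds on mixing that we know of come from general diameter estimates. For $k\ge4$ some $\rho_\tau\ne1$ fixes at least half of the cards, so the theorem of Bamberg et al.\ \cite{BGHHSS}, which extends one of Babai, Beals and Seress \cite{BBS}, gives polynomial bounds of large degree. For all $k$, Helfgott and Seress \cite{HS} give quasipolynomial bounds. Polylogarithmic mixing is known for the Thorp shuffle \cite{Morris}, recently with the optimal order on decks of size $2^m$ \cite{OAI}. That shuffle, however, tosses a separate coin for each of the $n$ pairs of cards.

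Let $X_T$ be a product of $T$ independent uniform elements of $S$, and let $U_T$ be uniform on $K\sigma^T$. Our main result is the following.

\begin{theorem}\label{mix}
There is an absolute constant $C$ with the following property. Let $(k,n)$ be generic, let $1\le r\le kn$ and $0<\varepsilon<1$, and suppose that
\[
T\ge(k\log_2kn)^C\bigl(r+\log(1/\varepsilon)\bigr).
\]
Then, for all $r$-tuples $\mathbf x$ and $\mathbf y$ of positions,
\[
\bigl|\Prob(\mathbf x^{X_T}=\mathbf y)-\Prob(\mathbf x^{U_T}=\mathbf y)\bigr|\le\varepsilon\,\Prob(\mathbf x^{U_T}=\mathbf y).
\]
\end{theorem}

Fix $k$, and let $t_{\rm mix}$ be the least $T$ for which $X_T$ is within $1/4$ of $U_T$ in total variation. For large $n$ the index of $K$ in $G_{k,kn}$ is at most $2$, while $X_T$ takes at most $k!^T$ values. This count and the case $r=kn$ of the theorem give
\[
c_k\,n\log n\le t_{\rm mix}\le n(\log n)^{O(1)}
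\]
for large generic decks, with $c_k>0$. The theorem also shows that any $r$ cards can be sent to any positions allowed by the group with $r(\log n)^{O(1)}$ perfect shuffles.

Let $\gamma$ be the spectral gap of the simple random walk on the undirected Cayley graph of $G_{k,kn}$ with respect to $S$. For fixed $k$, these graphs miss being expanders by only a power of $\log n$.

\begin{theorem}\label{gap}
There is an absolute constant $C$ such that, for all generic $(k,n)$,
\[
(k\log_2kn)^{-C}\le\gamma\le C(\log_kkn)^{-2}.
\]
\end{theorem}

For comparison, Kassabov \cite{Kas} designed generators that make the symmetric groups into expanders, and Chen et al.\ \cite{CHH} used them to obtain a polylogarithmic gap for random reversible circuits on $2^m$ points. Our proof does not use these results. As in the classification, the decisive case is that of two cards, and we need a quantitative form of $2$-transitivity. Norms below are $\ell^2$-norms, and $f^g(p)=f(p^{g^{-1}})$.

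\begin{theorem}\label{two}
Let $(k,n)$ be generic, with $kn$ sufficiently large. Let $\Omega_2$ be the set of ordered pairs of distinct positions, omitting the pairs with sum $2n-1$ if $k=2$. Then every function $f$ on $\Omega_2$ with sum zero satisfies
\[
\|f\|\le(k\log_2kn)^{300}\max_{\pi\in S}\|f-f^\pi\|.
\]
\end{theorem}

To pass from two cards to the whole deck, we construct words of polylogarithmic length whose supports have every order of magnitude. A random conjugate of a word moving a proportion about $1/r$ of the cards often moves exactly one of $r$ given cards, and this yields a gap in the representations that first occur on $r$-tuples.

Shrinking supports by commutators with random conjugates goes back to Bochert and to \cite{BBS}; see also \cite{BGHHSS,HSZ}. Isolating one point by pairwise independence is an idea of Valiant and Vazirani \cite{VV}. The elements $v_{ij}$ of Section 2 are, up to conjugation, of the kind used in \cite{Marsh}. Lemma \ref{alt} follows the fixed point ratio method of \cite{XZZZ}, and like that paper it depends on the classification of finite simple groups. We have not optimized the exponents, and we do not decide whether $t_{\rm mix}$ has order exactly $n\log n$.

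\smallskip
Section 2 sets up notation and studies some subgroups. Theorem \ref{two} is proved in Section 3, and Theorems \ref{mix} and \ref{gap} in Section 4.

\section{Preliminaries}

From now on $(k,n)$ is generic, $G=G_{k,kn}$, and
\[
N=kn,\qquad d=k\log_2N,\qquad n=k^st\ \text{ with }\ k\nmid t.
\]
Thus $t>1$ and $(k,t)\ne(4,2)$. All implied constants are absolute. Except in the last paragraph of Section 4, we assume that $N$ exceeds a sufficiently large absolute constant, so that $d$ is large too.

Put $\bar x=N-1-x$. If $k=2$, set $b=2$ and call the sets $\{x,\bar x\}$ \emph{cells}. If $k\ge3$, set $b=1$ and let the cells be the singletons. Put $\kappa=k^b$, and let $\nu=N/b$ be the number of cells. Let $W$ be the group of all permutations of $[N]$ that permute the cells, and let $\Omega_r$ be the set of $r$-tuples of positions lying in distinct cells. The derived subgroup $W'$ is perfect, it is transitive on $\Omega_r$ for $r\le\nu-2$, and $W/W'$ is elementary abelian of order at most $4$. The classification \cite{DGK,XZZZ} gives
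\[
W'\le G\le W.
\]

Let $|g|$ be the word length of $g$ in $S\cup S^{-1}$. For a vector $f$ in a unitary representation of $G$, put $\eta(f)=\max_{\pi\in S}\|f-f^\pi\|$. Then $\|f-f^g\|\le|g|\,\eta(f)$. The spectral gap of a transitive $G$-set $\Omega$ is the minimum of $\frac12\E_{\pi\in S}\|f-f^\pi\|^2$ over the unit functions $f$ on $\Omega$ with sum zero. We have
\begin{equation}\label{maxmean}
\eta(f)^2\le2\,\E_{\pi\in S}\|f-f^\pi\|^2.
\end{equation}
Indeed, let $\tilde f=\E_\tau f^{\rho_\tau}$, $p=\|f-\tilde f\|$ and $q=\|\tilde f-f^{\sigma^{-1}}\|$. Then $\eta(f)\le p+q$, and the expectation in \eqref{maxmean} equals $p^2+q^2$. Recall also that if $\Omega$ has gap $\gamma_\Omega$, then after $O(\gamma_\Omega^{-1}\log|\Omega|)$ steps every transition probability of the lazy walk is within a factor $1\pm10^{-3}$ of $1/|\Omega|$.

\begin{lem}\label{one}
If $F$ is a function on $[N]$ with sum zero, then $\|F\|\le2d\,\eta(F)$.
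\end{lem}
\begin{proof}
A random perfect shuffle sends $x$ to $kx+a$ modulo $N$, with $a$ uniform on $[k]$. After $m=\lceil\log_k2N\rceil\le d$ steps, the position is $k^mx+a'$ modulo $N$, with $a'$ uniform on $[k^m]$. So the $m$-step transition matrix is doubly stochastic with all entries at least $1/(2N)$. It therefore has norm at most $1/2$ on functions with sum zero, and it moves $F$ by at most $m\,\eta(F)$.
\end{proof}

The shuffle $\sigma$ fixes $N-1$, acts on $[N-1]$ as multiplication by $k$ modulo $N-1$, and commutes with $x\mapsto\bar x$. Since $x^{\sigma^{-1}}=\lfloor x/k\rfloor+n(x\bmod k)$, induction on $i\ge0$ gives
\begin{equation}\label{shift}
(x+ck^i)^{\sigma^{-i}}=x^{\sigma^{-i}}+c\qquad\text{whenever }x,\ x+ck^i\in[N].
\end{equation}
For $i\in\Z$, let $a_i(x)\in\Z_k$ be the residue of $x^{\sigma^{-i}}$. By \eqref{shift}, the sequence $a_0(x),\ldots,a_{R-1}(x)$ and the residue of $x$ modulo $k^R$ determine each other. Define $\Sigma_j\subseteq\Omega_2$ to be the set of pairs $(x,y)$ such that
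\[
\begin{cases}a_j(x)\ne a_j(y)&\text{if }k\ge3,\\ a_j(x)+a_{j+1}(x)\ne a_j(y)+a_{j+1}(y)&\text{if }k=2.\end{cases}
\]
Then $\Sigma_j=\Sigma_0^{\sigma^j}$, and membership of $\Sigma_0$ depends only on the residues of $x$ and $y$ modulo $\kappa$. For $k=2$ we have $a_i(\bar x)=1-a_i(x)$. Hence, for every $k$,
\begin{equation}\label{run}
(x,y)\notin\Sigma_j\cup\cdots\cup\Sigma_{j+R-1}\ \Longrightarrow\ y^{\sigma^{-j}}\equiv z^{\sigma^{-j}}\!\!\pmod{k^R}
\end{equation}
for some $z$ in the cell of $x$. In particular, any $\lceil\log_kN\rceil$ consecutive sets $\Sigma_j$ cover $\Omega_2$.

\smallskip
For $j\in\Z$, let $A_j=\{\sigma^{-j-1}\rho_\tau\sigma^{j+1}\mid\tau\in\Sym([k])\}$. Its elements have length at most $2|j|+4$. For $j\le s+1$, $j\ge0$, the permutation $\sigma^j$ sends $i+qN/k^j$ to $k^ji+q$, where $i\in[N/k^j]$ and $q\in[k^j]$. It follows that, for $j\in[s+1]$, the group $A_j$ acts as $\Sym([k])$ on the coefficient of $k^j$ in the base $k$ expansion of $x$. Likewise $B_j:=A_{j-s-1}$ acts on the coefficient of $k^j$ in $\lfloor x/t\rfloor$ and keeps $x\bmod t$ (compare \cite[Section 2]{Zhang}). For $1\le m\le s+1$, put
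\[
\Lambda_m=\langle A_j,B_j\mid j\in[m]\rangle.
\]
Cut $[N]$ into consecutive \emph{blocks} of length $k^mt$. Then $\Lambda_m$ acts in the same way on every block, so we may regard it as a permutation group on $[k^mt]$. This group depends only on $k$, $t$ and $m$, and as such it is defined for all $m\ge1$.

Consider $\Lambda_1$ acting on $\Z_{kt}$, and call the residue classes modulo $k$ \emph{columns}. For $i\in\Z_k$, let $\beta_i$ be the product of the transpositions $(x,x+1)$ with $x$ in column $i$. Then $\beta_i\in A_0$ for $i\ne-1$. The group $B_0$ contains the translation by $t$, which conjugates $\beta_i$ to $\beta_{i+t}$. As $k\nmid t$, we get $\beta_{-1}\in\Lambda_1$. Now follow $\beta_{-1}$ by the element of $A_0$ that swaps columns $0$ and $-1$, and conjugate by $A_0$. For all distinct $i,j\in\Z_k$, this gives an element $v_{ij}$ of $\Lambda_1$ that adds $k$ on column $i$, subtracts $k$ on column $j$ and fixes the other columns. It is a product of boundedly many elements of $A_0\cup B_0$.

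\begin{lem}\label{trans}
Let $(x_0,y_0)\in\Sigma_0$. There are a product $u$ of boundedly many elements of $A_0\cup A_1\cup B_0$, and a function $\lambda:\Z_\kappa\to\{0,1,-1\}$ taking each of the values $\pm1$ exactly once, such that $\lambda(x_0)=0$, $\lambda(y_0)=1$, and
\[
x^u=x+\kappa\lambda(x)\qquad\text{for all but $O(N/t)$ points }x\in[N].
\]
\end{lem}
\begin{proof}
If $k\ge3$, take $u=v_{ij}$, where $i$ is the column of $y_0$ and $j$ contains neither $x_0$ nor $y_0$. There are two exceptional points in each block.

Let $k=2$, and let $\alpha$ be the involution in $A_1$. Apart from $O(N/t)$ points, $v_{01}$ adds $2(-1)^{a_0(x)}$ to $x$, which changes $a_1(x)$. By \eqref{shift}, $\alpha$ adds $2(-1)^{a_1(x)}$ to all but $O(1)$ points $x$. So, apart from $O(N/t)$ points, $v_{01}^{\pm1}\alpha$ adds
\[
\pm2(-1)^{a_0(x)}-2(-1)^{a_1(x)}
\]
to $x$. For either choice of sign, this vanishes for one value of $a_0(x)+a_1(x)$ and takes the values $4$ and $-4$ on the two remaining classes modulo $4$. One of these two elements, or its inverse, is as required.
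\end{proof}

Let $\Delta_m$ be the set of multiples of $b$ in $[k^mt]$, and let $\Gamma_m$ be the group induced on $\Delta_m$ by its setwise stabilizer in $\Lambda_m$.

\begin{lem}\label{local}
The group $\Gamma_m$ is $2$-transitive for every $m\ge b$.
\end{lem}
\begin{proof}
We use induction on $m$. For $m=b$ there are two cases.

\step{Case 1.} $k\ge3$.

\smallskip
The group $\langle A_0,v_{ij}\mid i\ne j\rangle$ is transitive on the ordered pairs of points in different columns, because a third column is available. It also preserves the difference $D$ of two points in the same column, so it is transitive on such pairs with given $D\ne0$. The arc $[t]$ of $\Z_{kt}$ is not invariant under translation by $D$, so one of these pairs meets two different intervals $[it,(i+1)t)$. A transposition in $B_0$ then fixes the first point and adds $\pm t$ to the second. This puts them in different columns.

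\step{Case 2.} $k=2$.

\smallskip
Here $t\ge3$ is odd. Identify $2y\in\Delta_2$ with $y\in\Z_{2t}$. Then $\langle A_1,B_1\rangle$ acts as the transitive group $\Lambda_1$, which is generated by $y\mapsto y+(-1)^y$ and $y\mapsto y+t$. Its orbits on pairs consist of the pairs with a given even difference and the pairs with a given odd sum. The element $v_{01}$ adds $1+t$ to $t-1$ and to $2t-1$, and adds $1$ to every other $y$. As $2t>4$, some pair with a given odd sum avoids these two points, and $v_{01}$ increases its sum by $2$. So the pairs with odd sum lie in one orbit of $\Gamma_2$. For even $D\ne0$, the element $v_{01}$ sends $(t-1,t-1+D)$ to a pair with odd difference. Thus $\Gamma_2$ is $2$-transitive.

\medskip
Now suppose that $\Gamma_m$ is $2$-transitive. Write $\Delta_{m+1}=[k]\times\Delta_m$, where $B_m$ acts on the first factor and $\Gamma_m$ on the second. The pairs of distinct points that agree in the first coordinate lie in one orbit. So do those that agree in the second, and those that agree in neither. As $t>1$, all three kinds occur among the points $k^my$ with $y\in[kt]$. The groups $A_j$ and $B_j$ with $m-b<j\le m$ keep $x\bmod k^{m-b+1}$ and act on $\lfloor x/k^{m-b+1}\rfloor$ as $\Lambda_b$. By the case $m=b$, all pairs of distinct points $k^my$ lie in one orbit of $\Gamma_{m+1}$. Hence the three orbits coincide.
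\end{proof}

\begin{lem}\label{alt}
For fixed $k$ and $t$, we have $\Gamma_m\ge\Alt(\Delta_m)$ for all sufficiently large $m$.
\end{lem}
\begin{proof}
Some nonidentity element of $\Gamma_2$ has a fixed point. Hence, for all $m\ge2$, some nonidentity element of $\Gamma_m$ fixes a proportion at least $1/(k^2t)$ of the points.

By the classification of $2$-transitive groups \cite[Tables 7.3 and 7.4]{Cam}, one of large degree that does not contain the alternating group is affine, or is $\mathrm{Sp}_{2e}(2)$ of degree $2^{e-1}(2^e\pm1)$, or has socle $\mathrm{PSL}_e(q)$ and degree $(q^e-1)/(q-1)$, or has socle $\mathrm{PSU}_3(q)$, ${}^2B_2(q)$ or ${}^2G_2(q)$ in its natural action.

Suppose that $\Gamma_m$ is affine. Then $k^mt/b$ is a prime power, so $k$ and $t$ are powers of the same prime and $1<t<k$. As $(k,t)\ne(4,2)$, we have $k\ge8$. A transposition in $A_0$ then fixes more than half of the points, which is impossible in an affine group.

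Every prime divisor of $|\Delta_m|$ divides $kt$, so Zsigmondy's theorem bounds $e$ in terms of $kt$. Thus in the remaining cases $q\to\infty$ as $m\to\infty$. By \cite[Theorem 1]{LS}, a nonidentity element then fixes a proportion at most $4/(3q)$ of the points, unless the socle is $\mathrm{PSL}_2(q)$. In that case it fixes at most $\sqrt q+1$ of the $q+1$ points. For large $m$ this contradicts the first paragraph.
\end{proof}

\section{Proof of Theorem \ref{two}}

Extend $f$ by zero to $[N]^2$, and write $\|f\|_Z$ for the norm of its restriction to $Z$. For $c\ge0$, let $y\oplus c$ denote addition modulo $N-1$ if $y\in[N-1]$, and put $(N-1)\oplus c=N-1$. Define $f_c(x,y)=f(x,y\oplus c)$. Our plan is to show that a nearly invariant $f$ is close to every $f_c$, and so hardly depends on the second card.

\begin{proof}[Proof of Theorem \ref{two}]
Any two points of $\Omega_2$ are joined by a word of length at most $N^2$, so $\|f\|\le N^3\eta(f)$. We may therefore assume that $N\ge d^{100}$. Suppose for a contradiction that $\|f\|=1$ and $\eta:=\eta(f)<d^{-300}$.

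\step{Step 1.} If $|E|\le d^{-60}N$, then $\|f\|_{[N]\times E}$ and $\|f\|_{E\times[N]}$ are at most $2d^{-30}$.

\smallskip
The function $F(y)=\|f(\cdot,y)\|$ has norm $1$ and satisfies $\eta(F)\le\eta$. By Lemma \ref{one}, it is within $2d\eta$ of its mean, which is at most $N^{-1/2}$. So $\|F\|_E\le(|E|/N)^{1/2}+2d\eta$. The other bound is symmetric.

\step{Step 2.} We have $\|f-f_{c\kappa}\|_{\Sigma_0}\le d^{-20}$ for $0\le c\le d^{11}$.

\smallskip
We first find a set $E$ with $|E|\le d^{-75}N$, and at most $d^{164}$ elements of $G$ of length at most $d^{166}$, such that every $(x,y)\in\Sigma_0$ with $x,y\notin E$ is sent to $(x,y+\kappa)$ by one of these elements.

If $t\ge d^{80}$, apply Lemma \ref{trans} to each of the at most $\kappa^2\le d^2$ pairs of residues, and let $E$ be the union of the exceptional sets.

If $t<d^{80}$, choose the least $m\ge2$ with $M:=k^mt\ge d^{80}$. Then $M\le d^{82}<N$, so $m\le s+1$. Let $E$ consist of the last $\kappa$ points of every block of length $M$. Take $(x,y)\in\Sigma_0$ with $y\notin E$, and let $x',y'\in[M]$ be the residues of $x$ and $y$. By Lemma \ref{local}, some element of $\Lambda_m$ sends $(x',y')$ to $(x',y'+\kappa)$. For $k=2$ we use here that $\Lambda_m$ commutes with $z\mapsto M-1-z$: replacing the odd points by their images under this map turns both pairs into pairs of distinct points of $\Delta_m$. The element can be chosen as a product of at most $M^2$ generators of $\Lambda_m$, and it sends $(x,y)$ to $(x,y+\kappa)$. One element for each $(x',y')$ suffices.

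In either case,
\[
\sum_{(x,y)\in\Sigma_0,\ x,y\notin E}|f(x,y)-f(x,y+\kappa)|^2\le d^{164}(d^{166}\eta)^2\le d^{-104}.
\]
Let $E_c$ be the set of $y$ for which one of $y,y+\kappa,\ldots,y+c\kappa$ lies in $E$ or is at least $N-1$. Then $|E_c|\le d^{-60}N$. On the pairs in $\Sigma_0$ with $x\notin E$ and $y\notin E_c$, telescoping bounds the norm of $f-f_{c\kappa}$ by $cd^{-52}$. On the other pairs, Step 1 bounds it by $8d^{-30}$.

\step{Step 3.} Let $R$ be least with $k^R\ge d^{10}$, and let $U$ be the complement in $[N]^2$ of $\Sigma_{-b-R}\cup\cdots\cup\Sigma_{-b}$. Then $\|f\|_U^2\le4d^{-9}$.

\smallskip
Note that $k^R\le d^{11}$ and $R<d$. Put $Z_j=\Sigma_j\setminus(\Sigma_{j+1}\cup\cdots\cup\Sigma_{j+R+1})$, and let $Z$ consist of the pairs $(x,y)\in Z_0$ with $y+\kappa k^R<N-1$. For such a pair, \eqref{shift} and \eqref{run} give
\[
(y+c\kappa)^{\sigma^{-b}}\equiv z^{\sigma^{-b}}+c\pmod{k^R}\qquad(c\in[k^R])
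\]
for some $z$ in the cell of $x$. So a given pair can be written as $(x,y+c\kappa)$, with $(x,y)\in Z$ and $c\in[k^R]$, in at most two ways. Hence $\sum_{c\in[k^R]}\|f_{c\kappa}\|_Z^2\le2$, and $\|f_{c\kappa}\|_Z\le\sqrt2\,d^{-5}$ for some $c$. By Steps 1 and 2, and since $Z_j=Z_0^{\sigma^j}$,
\[
\|f\|_{Z_j}\le\sqrt2\,d^{-5}+d^{-20}+2d^{-30}+|j|\eta\le2d^{-5}\qquad(|j|\le3d).
\]
A pair in $U\cap\Omega_2$ lies in $\Sigma_j$ for one of the $\lceil\log_kN\rceil\le d$ values of $j$ just below $-b-R$. For the largest such $j$ it lies in $Z_j$. Summing over $j$ proves the claim.

\step{Step 4.} We have $\|f-f_c\|\le4d^{-3}$ for every $c\in[N-1]$.

\smallskip
We use the identity $(y\oplus1)^{\sigma^i}=y^{\sigma^i}\oplus k^i$. For $0\le i\le R$, it gives
\[
\|f-f_1\|_{\Sigma_{-b-i}}\le\|f-f_{\kappa k^i}\|_{\Sigma_0}+2(b+i)\eta\le2d^{-20}.
\]
So $f-f_1$ has norm at most $d^{-19}$ on the complement of $U$. As $\|f_1\|=\|f\|=1$, it follows that $\|f_1\|_U^2\le\|f\|_U^2+2d^{-19}\le5d^{-9}$. Therefore $\|f-f_1\|\le d^{-4}$. By the same identity, $\|f-f_{k^i}\|\le2d^{-4}$ for $0\le i\le d$. Every $c\in[N-1]$ is a sum of at most $2d$ such powers of $k$, and the claim follows.

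\medskip
Finally, the average of $f_c$ over $c\in[N-1]$ agrees with a function $\phi(x)$ of $x$ alone, except where $y=N-1$. Regard $\phi$ as a function on $[N]^2$. By Steps 1 and 4,
\[
\|f-\phi\|\le4d^{-3}+2d^{-30}+(N-1)^{-1/2}<1/2.
\]
So the orthogonal projection $F$ of $f$ onto the functions of $x$ alone has $\|F\|\ge1/2$. But $F$ has sum zero and $\eta(F)\le\eta$, so Lemma \ref{one} gives $\|F\|\le2d\eta$. This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{mix} and \ref{gap}}

Call $g\in G$ \emph{$L$-balanced} if it is a word of length at most $L$ with equally many letters from $S$ and from $S^{-1}$. For $L\ge2$, collecting the powers of $\sigma$ writes such an element as a product of at most $L$ elements of $A_{-L}\cup\cdots\cup A_L$. Call $g$ \emph{short} if it is $d^{O(1)}$-balanced. The elements of $A_j$ are short for $j=O(d)$, and conjugating a short element by any element of length $d^{O(1)}$ gives a short element.

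For $g\in W$, let $\theta(g)$ be the proportion of cells moved by $g$, and let $\delta(g)$ be the proportion of positions moved by $g$. Then $\theta(g)\le\delta(g)$, with equality if $k\ge3$. We write $[g,h]=g^{-1}h^{-1}gh$.

\begin{lem}\label{base}
There are an absolute constant $c_0>0$ and a short element $h_0$ with $c_0\le\theta(h_0)\le1/100$.
\end{lem}
\begin{proof}
Let $t_0$ be a large absolute constant, to be fixed in Case 2.

\step{Case 1.} $k\ge200$.

\smallskip
Take $h_0=\rho_\tau$, where $\tau$ moves exactly $\lfloor k/100\rfloor$ piles.

\step{Case 2.} $k<200$ and $t\ge t_0$.

\smallskip
Say that $g\in G$ is \emph{modelled} by a permutation of $\Z$ if the two agree at all but $O(N/t)$ points of $[N]$. This relation is preserved by a bounded number of products and inverses. For $0\le i\le14$, let $e_i(x)$ be the residue of $x^{\sigma^{-bi}}$ modulo $\kappa$. By \eqref{shift}, $e_i$ extends to a function on $\Z$ with $e_i(x+\kappa^i)=e_i(x)+1$. Thus $e_0,\ldots,e_{14}$ are coordinates on $\Z_{\kappa^{15}}$.

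Take $u$ and $\lambda$ from Lemma \ref{trans}. By \eqref{shift}, $u_i=\sigma^{-bi}u\sigma^{bi}$ is modelled by $x\mapsto x+\kappa^{i+1}\lambda(e_i(x))$. For $i\le13$, the power $z_i=u_i^{\kappa^{13-i}}$ is therefore modelled by $x\mapsto x+\kappa^{14}\lambda(e_i(x))$. This map adds $\lambda(e_i)$ to $e_{14}$ and keeps the other coordinates. Let $D$ be the operator $(D\phi)(y)=\phi(y-1)$ on functions on $\Z_\kappa$. Then the short element
\[
h_0=[\ldots[[u_{14},z_0],z_1],\ldots,z_{13}]
\]
is modelled by $x\mapsto x+\kappa^{15}\mu(x)$, where
\[
\mu(x)=\Bigl(\prod_{i=0}^{13}\bigl(D^{\lambda(e_i(x))}-1\bigr)\lambda\Bigr)(e_{14}(x)).
\]
We have $\mu(x)=0$ unless $\lambda(e_i(x))\ne0$ for all $i\le13$. On the other hand $(D-1)^{14}\lambda\ne0$, since $D$ is diagonalizable and $\lambda$ is not constant. So the support of $\mu$ has density between $\kappa^{-15}$ and $(2/3)^{14}<1/200$. As $\mu$ is bounded, the model sends only $O(1)$ points $x$ to $\bar x$. Hence $\kappa^{-15}/2\le\theta(h_0)\le1/100$ if $t_0$ is large enough.

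\step{Case 3.} $k<200$ and $t<t_0$.

\smallskip
There are finitely many such pairs $(k,t)$. For each, Lemma \ref{alt} gives an $m$ with $|\Delta_m|\ge300$ and $\Gamma_m\ge\Alt(\Delta_m)$. As $N$ is large, $m\le s+1$. Let $h_0\in\Lambda_m$ induce a $3$-cycle on $\Delta_m$. It is a bounded word in the generators of $\Lambda_m$, so it is short. Every cell contains exactly one multiple of $b$, so $\theta(h_0)=3/|\Delta_m|$.
\end{proof}

By Theorem \ref{two} and \eqref{maxmean}, the lazy walk provides a random element $w$ of $G$, always of length $d^{O(1)}$, such that
\begin{equation}\label{pair}
\frac{0.999}{|\Omega_2|}\le\Prob(p^w=p')\le\frac{1.001}{|\Omega_2|}\qquad(p,p'\in\Omega_2).
\end{equation}

\begin{lem}\label{scales}
There is an absolute constant $0<c<1/10$ such that, for every integer $R$ with $1\le R\le c\nu$, some short element $g_R\in W'$ satisfies $\theta(g_R)\ge c/R$ and $\delta(g_R)\le1/(100R)$.
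\end{lem}
\begin{proof}
Suppose first that $\theta(g),\theta(h)\le1/100$ and $m:=\theta(g)\theta(h)\nu\ge1000$. We claim that, for some value of $w$, the element $g*h:=[g,h^w]^2$ satisfies
\begin{equation}\label{star}
\tfrac12\theta(g)\theta(h)\le\theta(g*h)\le\delta(g*h)\le4\theta(g)\theta(h).
\end{equation}
Let $P$ and $Q$ be the sets of cells moved by $g$ and by $h'=h^w$, and let $I=P\cap Q$. By \eqref{pair}, $\E|I|\ge0.999m$ and $\E|I|^2\le1.001(m^2+m)$. So $\E(|I|-m)^2\le0.005m^2$. Call a cell $X\in I$ \emph{bad} if $X^g\in Q$, or $X^{g^{-1}}\in Q$, or $X^{h'}\in P$. By \eqref{pair}, the expected number of bad cells is at most $1.001m(2\theta(h)+\theta(g))\le0.04m$. By the inequalities of Chebyshev and Markov, for some $w$ we have $3m/4\le|I|\le5m/4$ and at most $m/4$ bad cells.

If $X\in I$ is not bad, then $[g,h']$ sends $X$ to $X^{h'}$ and $X^{h'}$ to $X^g$. So its square moves at least $m/2$ cells. Also $[g,h']$ fixes every cell outside $I\cup I^g\cup I^{h'}$, and its square fixes these cells pointwise. This proves \eqref{star}.

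Now put $c=c_0^2/8000$ and $\alpha=c_0^2/(8R)$, so that $\alpha\nu\ge1000$. Start with $h_0$ from Lemma \ref{base}, write $\theta_i=\theta(h_i)$, and define $h_{i+1}=h_i*h_i$ as long as $\theta_i^2\ge\alpha$. Since $4\theta_{i+1}\le(4\theta_i)^2$, the sequence stops at some $h_q$ with $1\le q\le\log_2\log_2N$.

Set $g=h_q$. For $i=q-1,\ldots,0$ in turn, replace $g$ by $g*h_i$ as long as $\theta(g)\theta_i\ge\alpha$. By \eqref{star}, $\theta(g)\ge\alpha/2$ throughout. At the start of stage $i$ we have $\theta(g)<\alpha/\theta_{i+1}\le2\alpha/\theta_i^2$. Each replacement multiplies $\theta(g)$ by at most $4\theta_i$, so after two replacements $\theta(g)\theta_i\le32\alpha\theta_i<\alpha$. Thus each stage has at most two replacements. At the end, $\theta(g)<\alpha/c_0$, and so
\[
\theta(g)\ge\alpha/2\ge c/R,\qquad\delta(g)\le8\theta(g)\le c_0/R\le1/(100R).
\]
We used at most $3q$ operations. Each multiplies a common bound for the lengths of our words, including $w$, by at most $16$. As $16^{3q}\le(\log_2N)^{12}$, the element $g_R=g$ is short. It lies in $W'$ since it is the square of a commutator.
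\end{proof}

\begin{lem}\label{key}
There is an integer $L=d^{O(1)}$ with the following property. If $f$ is a vector in a unitary representation of $W$, orthogonal to the vectors fixed by $W'$, then $\|f-f^h\|\ge\|f\|/d$ for some $L$-balanced element $h$.
\end{lem}
\begin{proof}
Define the \emph{level} of an irreducible representation $V$ of $W$ to be the least $r$ such that $V\otimes\chi$ occurs in the space of functions on $\Omega_r$, for some linear character $\chi$ of $W$. It exists because $W$ is regular on $\Omega_\nu$, and it is $0$ exactly when $W'$ acts trivially. We proceed in three steps.

\step{Step 1.} Let $V$ have level $r$, where $1\le r\le R<2r$ and $R\le c\nu$. Then the random element $h=g_R^w$ satisfies $\E\|f-f^h\|^2\ge\frac c{12}\|f\|^2$ for all $f\in V$.

\smallskip
As $\chi(h)=1$, we may assume that $V$ consists of functions on $\Omega_r$. A \emph{line} is a subset of $\Omega_r$ obtained by fixing all entries but one. It has $N'=N-b(r-1)\ge0.9N$ points. Summation over one entry is a $W$-map to the functions on $\Omega_{r-1}$, and it kills $V$ by the minimality of $r$. So $f$ has sum zero on every line.

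Write $\theta=\theta(g_R)$ and $\delta=\delta(g_R)$. The element $g_R$ sends exactly $\theta N$ positions out of their cells. For $(x,y)\in\Omega_2$, it follows from \eqref{pair} that
\begin{equation}\label{move}
\Prob(x^h=y)\ge\frac{0.9\,\theta}N,\qquad\Prob(x\text{ leaves its cell and }y^h\ne y)\le2\theta\delta.
\end{equation}
Fix a line $\ell$ and a tuple $X\in\ell$, with free entry $x$. Call $Y\in\ell$ \emph{good} for $X$ if $\Prob(X^h=Y)\ge\theta/(2N)$. Suppose that $Y$ is not good and that its free entry $y$ is outside the cell of $x$. Then, with probability at least $0.4\,\theta/N$, the element $h$ sends $x$ to $y$ and moves another entry of $X$. These events are disjoint for different $y$, and by \eqref{move} their union has probability at most $2r\theta\delta$. So at most $5r\delta N+2\le N/20+2\le N'/10$ points of $\ell$ are not good for $X$.

Let $J(X)$ be the sum of $|f(X)-f(Y)|^2$ over the points $Y$ good for $X$. At least $0.8N'$ points are good for both of any two points $X,X'\in\ell$. Hence
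\[
0.8N'\,|f(X)-f(X')|^2\le2J(X)+2J(X').
\]
Sum this over $X$ and $X'$, using that $f$ has sum zero on $\ell$. We get $\sum_{X\in\ell}J(X)\ge0.4N'\|f\|_\ell^2$, and so
\[
\sum_{X,Y\in\ell}\Prob(X^h=Y)\,|f(X)-f(Y)|^2\ge\frac\theta6\,\|f\|_\ell^2.
\]
Every point of $\Omega_r$ lies on $r$ lines, and two distinct points lie on at most one common line. Summing over all lines gives $\E\|f-f^h\|^2\ge r\theta\|f\|^2/6$. Since $r\theta\ge c/2$, the claim follows.

\step{Step 2.} For $(x,y,z)\in\Omega_3$, define a \emph{$3$-cycle} of $W$ to be $(x,y,z)$ if $k\ge3$, and $(x,y,z)(\bar x,\bar y,\bar z)$ if $k=2$. Then all $3$-cycles of $W$ are short.

\smallskip
Let $m$ be bounded. As $W'$ is transitive on $\Omega_m$, every irreducible constituent of the functions on $\Omega_m$ with sum zero has level between $1$ and $m$. Choose $R$ at random among the powers of $2$ less than $2m$, and apply Step 1 to each summand of an orthogonal decomposition. Together with \eqref{maxmean}, this shows that $\Omega_m$ has spectral gap at least $d^{-O(1)}$. So any two points of $\Omega_m$ are joined by a word of length $d^{O(1)}$.

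For $R=\lfloor c\nu\rfloor$, the support of $g=g_R$ is a union of at most $1/c$ cells, and $g$ moves at least one cell. We can therefore conjugate $g$ by a word of length $d^{O(1)}$ to an element $g'$ such that the supports of $g$ and $g'$ meet in a single cell, moved by both. Then $[g,g']$ is a short $3$-cycle. The case $m=3$ now gives all the others.

\step{Step 3.} Let $V$ have level $r>c\nu/2$. Then a uniformly random $3$-cycle $h$ satisfies $\E\|f-f^h\|^2\ge\frac c2\|f\|^2$ for all $f\in V$.

\smallskip
We use standard facts on symmetric and hyperoctahedral groups \cite{JK,GP}. The representation $V$ is labelled by two partitions $\lambda^+,\lambda^-$ of total size $\nu$, where $\lambda^-$ is empty if $k\ge3$. Its restriction to $\Sym([\nu])$ is induced from the outer product of the two Specht modules. By the branching rule, $V$ occurs on $\Omega_j$ if the first row of $\lambda^+$ has length at least $\nu-j$. Tensoring with linear characters transposes the partitions and, for $k=2$, interchanges them. So every row and column of $\lambda^\pm$ has length at most $\nu-r$.

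The content of the box in row $i$ and column $j$ is $j-i$. On the Specht module of a partition of $m$, the sum of all $3$-cycles acts as the sum of the squared contents minus $\binom m2$. Group the off-diagonal boxes into the arms and legs of the diagonal boxes. An arm or leg of length $a\le\nu-r-1$ contributes $1^2+\cdots+a^2\le a(\nu-r)^2/3$. There are $\nu(\nu-1)(\nu-2)/3$ three-cycles in $\Sym([\nu])$, so the character $\psi$ of $V$ satisfies
\[
\frac{\psi(h)}{\psi(1)}\le\frac{(\nu-r)^2}{(\nu-1)(\nu-2)}\le1-\frac r{2\nu}\le1-\frac c4.
\]
The $3$-cycles form a conjugacy class of $W$. By Schur's lemma, $\E\|f-f^h\|^2=2(1-\psi(h)/\psi(1))\|f\|^2$, which proves the claim.

\medskip
Now choose uniformly one of the following at most $d$ distributions: that of $g_R^w$, for a power $R\le c\nu$ of $2$, or that of a random $3$-cycle. The resulting random element $h$ is always short. By Steps 1 and 3, it satisfies $\E\|f-f^h\|^2\ge c\|f\|^2/(12d)$ in every irreducible representation of positive level, and hence in every orthogonal sum of them. As $d$ is large, the lemma follows.
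\end{proof}

We can now prove the two main theorems.

\begin{proof}[Proof of Theorem \ref{gap}]
Let $f$ be a function on $G$ with sum zero. Extend it by zero to $W$, which acts by right translation. Write $f=f'+f''$, where $f'$ is the orthogonal projection onto the $W'$-invariant functions. Both $\eta(f')$ and $\eta(f'')$ are at most $\eta(f)$. Lemma \ref{key} gives $\|f''\|\le dL\,\eta(f)$. The function $f'$ is a function on $G/W'$ with sum zero, and every element of $G/W'$ has length at most $2$. So $\|f'\|\le2\eta(f)$. By \eqref{maxmean}, $\gamma\ge d^{-O(1)}$.

For the upper bound, put $m=\lfloor\frac12\log_kN\rfloor$. As $\gamma\le2$, we may assume that $m\ge2$. The functions $\chi_j(x)=N^{-1/2}\exp(2\pi\mathrm i\,k^jx/N)$ on $[N]$, for $0\le j\le m$, are orthonormal and have sum zero. Let
\[
F=\sum_{j=0}^{m-1}\sin(\pi j/m)\,\chi_j,\qquad\text{so that }\ \|F\|^2=m/2.
\]
A perfect shuffle $g$ sends $x$ to $kx+a$ modulo $N$ with $a\in[k]$. Hence $\|\chi_j^{g^{-1}}-\chi_{j+1}\|\le2\pi k^{j+1}/N$, and
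\[
\|F-F^g\|\le\pi m^{-1/2}+4\pi N^{-1/2}\le5\pi m^{-1/2}.
\]
Since $F$ lifts to a function on $G$ with sum zero, $\gamma\le25\pi^2/m^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mix}]
The quotient $G/K$ is cyclic and $W'$ is perfect, so $W'\le K$. As $W/W'$ is elementary abelian, it follows that $|G:K|\le2$ and that $K=W'A_j$ for every $j$. Moving the powers of $\sigma$ to the right gives
\[
X_T=\alpha_1\alpha_2\cdots\alpha_T\,\sigma^T,
\]
where the $\alpha_j$ are independent and $\alpha_j$ is uniform on $A_{-j}$. Let $E_j$ be the operator of averaging over $A_j$, acting on the functions on $K$ with sum zero. It is an orthogonal projection. We claim that a product of $2L+1$ consecutive operators $E_j$ has norm at most $1-d^{-O(1)}$.

After conjugating by a power of $\sigma$, we may take the indices to be $L,L-1,\ldots,-L$. Each $E_j$ kills the $W'$-invariant functions with sum zero and preserves their orthogonal complement. So let $f_0$ be a unit vector in that complement, and let $f_1,\ldots,f_{2L+1}$ be its successive projections. Put
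\[
\xi=1-\|f_{2L+1}\|^2=\sum_{i=0}^{2L}\|f_i-f_{i+1}\|^2.
\]
Then $\|f_0-f_i\|\le\sqrt{(2L+1)\xi}$ for all $i$. Every element of $A_{-L}\cup\cdots\cup A_L$ fixes some $f_i$, so it moves $f_0$ by at most twice this amount. Extend $f_0$ by zero to $W$ and apply Lemma \ref{key}. We get $1/d\le2L\sqrt{(2L+1)\xi}$, which proves the claim.

The functions on the orbit $\mathbf x^K$ embed in the functions on $K$, and $|\mathbf x^K|\le N^r$. By the claim, at every point of this orbit the law of $\mathbf x^{\alpha_1\cdots\alpha_T}$ differs from the uniform law by a relative error of at most
\[
N^r\bigl(1-d^{-O(1)}\bigr)^{\lfloor T/(2L+1)\rfloor}.
\]
Since $\log N\le d$, this is at most $\varepsilon$ when $T\ge d^C(r+\log(1/\varepsilon))$ and $C$ is large enough. Applying $\sigma^T$ gives the stated inequality.
\end{proof}

It remains to remove the assumption that $N$ is large, which excluded only finitely many pairs $(k,n)$. For each of them $\gamma>0$. Also the groups $A_j$, taken over one full period of $\sigma$, generate $K$, so the product of the corresponding projections $E_j$ has norm less than $1$. Thus Theorems \ref{mix} and \ref{gap} hold for these pairs too, after increasing $C$.

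\end{document}
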